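\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\D}{{\mathbb D}}
\newcommand{\M}{{\cal M}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Sca}{{\rm Sca}}
\newcommand{\Area}{{\rm Area}}
\newcommand{\df}{{\mathfrak d}}

\begin{document}
\title{Upper bounds for Weil--Petersson curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}
Let $\M_{g,n}$ be the moduli space of hyperbolic surfaces of genus $g$ with $n$
cusps. Set $N:=3g-3+n\geq 1$. Denote by $\Ric$ and $\Sca$ the Ricci and scalar
curvatures of the Weil--Petersson metric, normalized as in Section \ref{s22}.
We prove that
\begin{equation}\label{summary}
\Ric<-\frac{1}{17\pi}\quad\mbox{on every }\M_{g,n},\qquad\qquad
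\Sca<-\frac{13(g-1)}{4\pi}\quad\mbox{on }\M_g .
\end{equation}
So the Ricci curvature is negative uniformly in the topological type. The second
inequality is optimal: it becomes false if any positive constant is subtracted
from the right hand side. We find all sequences of surfaces for which it is
asymptotically an equality.

\vskip 2mm
Ahlfors \cite{A} showed that these curvatures are negative. Royden \cite{R}
conjectured a negative upper bound on each $\M_g$. Tromba \cite{Tr} and Wolpert
\cite{W1} computed the curvature tensor in 1986, and obtained
\begin{equation}\label{TW}
\Ric\leq-\frac{1}{2\pi(g-1)},\qquad\qquad \Sca\leq-\frac{9g-6}{4\pi}.
\end{equation}
The first bound is in fact a bound for the holomorphic sectional curvature, and
for that curvature the order $1/g$ is correct, by a theorem of Wu \cite{Wu}.
Lower bounds independent of the genus were found by Huang \cite{Hu}, Teo
\cite{Te} and Bridgeman--Wu \cite{BW}. Wolf and Wu \cite{WW} determined the
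scalar curvature up to a bounded factor. As far as we know, it remained open
whether the Ricci curvature can approach zero as the genus grows, and what the
optimal upper bound for the scalar curvature is. We answer both questions.

\subsection{The Ricci curvature}

\begin{theorem}\label{thRic}
For every $(g,n)$, every $X\in\M_{g,n}$ and every unit tangent vector $\mu$ at $X$,
$$
\Ric(\mu)\leq-\frac{3\sqrt2-4}{4\pi}<-\frac1{17\pi}.
$$
\end{theorem}

We prove this in Section \ref{sRic}. There is no assumption on the injectivity
radius. We do not claim that the constant is optimal. By Theorem \ref{thOpt}
below, no constant smaller than $-13/12\pi$ can work.

Combined with Teo's lower bound \cite{Te}, the theorem shows that on the
$\varepsilon$-thick part of $\M_g$ the Ricci curvature lies between two negative
constants which depend only on $\varepsilon$.

\subsection{The scalar curvature}

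\begin{theorem}\label{thSca}
For every $X\in\M_{g,n}$ one has
$$
\Sca(X)<-\frac{13}{9}\cdot\frac{N^2}{\Area(X)}.
$$
In particular, for $X\in\M_g$ the {\rm defect}
$$
\df(X):=-\Sca(X)-\frac{13(g-1)}{4\pi}
$$
is positive.
\end{theorem}

This improves (\ref{TW}) in every genus. Takhtajan and Teo \cite{TT} showed that
the Weil--Petersson metric of the universal Teichm\"uller space is
K\"ahler--Einstein, with Ricci curvature $-13/12\pi$. Since
$13(g-1)/4\pi=N\cdot 13/12\pi$, Theorem \ref{thSca} says that at each point of
$\M_g$ the mean eigenvalue of the Ricci tensor is below this universal value.

\begin{theorem}\label{thOpt}
Set $\df_g:=\inf_{X\in\M_g}\df(X)$.

(i) One has $\df_g=O(g^{-1/3})$ along an infinite sequence of genera.

(ii) One has $\df_g\leq\pi/12+O(1/g)$ for all $g$.
\end{theorem}

Thus $\sup_{\M_g}\Sca=-13(g-1)/4\pi+O(1)$.

\paragraph{The extremal surfaces.}
Denote by $r(x)$ the injectivity radius of $X$ at $x$. Set
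$$
\Lambda(X):=\sum_{\ell(\alpha)\leq1}\frac1{\ell(\alpha)},
$$
where $\alpha$ runs through the unoriented primitive closed geodesics. A sequence
$X_j$ converges to the hyperbolic plane in the sense of Benjamini--Schramm if for
every $R$ the set $\{r\leq R\}$ has area $o(\Area(X_j))$.

\begin{theorem}\label{thExt}
Let $X_j$ be closed hyperbolic surfaces of genus $g_j$. Then
$\Sca(X_j)/(g_j-1)\to-13/4\pi$ if and only if $X_j$ converges to the hyperbolic
plane in the sense of Benjamini--Schramm and $\Lambda(X_j)/g_j\to0$.
\end{theorem}

We prove Theorem \ref{thSca} in Section \ref{sSca}, and Theorems \ref{thOpt} and
\ref{thExt} in Section \ref{sDef}.

\subsection{Determinants of Laplacians}
Let $Z(s)$ be the Selberg zeta function of a closed surface $X$. Let
$\det'\Delta$ be the regularized determinant of its Laplacian. Both are functions
on the Teichm\"uller space. Fedosova, Rowlett and Zhang \cite{FRZ} showed that
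for large $s$ the complex Hessian of $\log Z(s)$ can have eigenvalues of both
signs. At $s=2$ its trace always has the same sign. Let
$\Box=g^{i\overline j}\partial_i\partial_{\overline j}$ be the Weil--Petersson
Laplacian.

\begin{corollary}\label{corZ}
On the Teichm\"uller space of genus $g\geq2$ one has
$$
\Box\log Z(2)=-\df<0,\qquad\qquad \Box\log{\det}'\Delta<-\frac1{2\pi}.
$$
In particular, neither $Z(2)$ nor $\det'\Delta$ has a local minimum.
\end{corollary}

The second inequality is an elementary companion of the first. Both are derived
in Section \ref{sDet} from the local index theorem of Zograf and Takhtajan
\cite{ZT}.

\subsection{The method}
The curvature tensor is a sum of two integrals over $X\times X$. In each of them
two differentials are placed at either point, and the points are joined by a
Green kernel. Taking a trace produces the Bergman kernel of quadratic
differentials. The bounds (\ref{TW}) keep only the contribution of the constant
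functions to the Green kernel, and this is the source of the factor $1/(g-1)$.

For Theorem \ref{thRic} we bound the Green operator from below by a smooth
positive definite kernel. This kernel provides a family of cut-off functions, to
each of which we apply H\"ormander's estimate. The argument is an analog of the
IMS localization formula for Schr\"odinger operators, see \cite{S}. The kernel is
the one of the Berezin transform \cite{Be}. Its weight is chosen so that every
element of the fundamental group contributes with the same sign.

For Theorem \ref{thSca} we use a mean value formula on the universal cover. It
replaces the constant $1/3$ in an inequality of Wolf \cite{Wf} by $4/9$. Wolf and
Wu \cite{WW} used Wolf's inequality to compare the scalar curvature with the
$L^2$-norm of the Bergman density, and we follow them in this. With the constant
$1/3$ our argument would give $12$ instead of $13$ in (\ref{summary}).

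\section{The curvature integrals}

\subsection{The Green kernel}\label{s21}
Write $X=\Gamma\backslash\D$. The unit disc $\D$ carries the metric
$\rho|dz|^2$, $\rho=4(1-|z|^2)^{-2}$, with the distance $d$ and the area form
$dA$. Let $\Delta\leq0$ be the Laplace--Beltrami operator. Set
$$
u(z,w):=\cosh^2\frac{d(z,w)}2=\frac{|1-z\overline w|^2}{(1-|z|^2)(1-|w|^2)}.
$$
For radial functions we use the variable $t=|z|^2$. Then $u(0,z)=(1-t)^{-1}$, and
\begin{equation}\label{radial}
\int_\D F(t)\,dA=4\pi\int_0^1F(t)\frac{dt}{(1-t)^2}.
\end{equation}

The Green operator $D:=(1-\Delta/2)^{-1}$ is self-adjoint on $L^2(X)$. One has
$0\leq D\leq1$ and $D1=1$. Its kernel is
$G(x,y)=\sum_{\gamma\in\Gamma}G_0(x,\gamma y)$. Here $G_0$ is the
${\rm Aut}(\D)$-invariant kernel with
\begin{equation}\label{G0}
G_0(0,z)=\frac1\pi\Bigl(\frac{1+t}{2(1-t)}\log\frac1t-1\Bigr).
\end{equation}
It is positive, has integral $1$, and is $O(e^{-2d})$ for $d\geq1$.

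\subsection{The Bergman kernel and the curvature}\label{s22}
The pointwise norm of a quadratic differential $q=f\,dz^2$ is $|q|:=|f|/\rho$.
Two differentials give a function $q\,\overline{q'}:=f\overline{f'}/\rho^2$. Let
$Q(X)$ be the space of holomorphic quadratic differentials on $X$ with
$\|q\|^2:=\int_X|q|^2dA<\infty$. Its dimension is $N$. In a cusp $|q|$ decays
exponentially as a function of the height. The tangent vector $\mu=\overline f/\rho$
corresponding to $q$ has the Weil--Petersson norm $\|q\|$.

Choose an orthonormal basis $q_1,\dots,q_N$ of $Q(X)$. The Bergman density is
$$
B:=\sum_j|q_j|^2,\qquad \int_XB\,dA=N.
$$
Given $x$, choose a disc coordinate centered at a lift of $x$. Write
$q_j=f_j\,dz^2$, and set
$$
K_x:=\sum_j\frac{\overline{f_j(0)}}{4}\,q_j\in Q(X).
$$
The coefficient of $K_x$ at $z=0$ is $4B(x)$. So $|K_x(x)|=B(x)$. The function
$|K_x(y)|$ does not depend on the choices, and $|K_x(y)|^2\leq B(x)B(y)$.

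We use the formula of Tromba and Wolpert \cite{Tr}, \cite{W1} in the
normalization of \cite[Section 2]{BW}. It says that for the unit vector $\mu$
corresponding to $q$,
\begin{equation}\label{ric}
-\Ric(\mu)={\rm I}(q)+{\rm II}(q),\qquad
{\rm I}(q):=\langle D|q|^2,B\rangle,\quad
{\rm II}(q):=\sum_j\langle D(q\overline q_j),q\overline q_j\rangle .
\end{equation}
The brackets denote the scalar product of $L^2(X)$. The scalar curvature is the
sum of the Ricci curvatures over an orthonormal basis. Therefore
\begin{equation}\label{sca}
-\Sca(X)=\langle DB,B\rangle+\int_X\int_XG(x,y)|K_x(y)|^2\,dA(y)\,dA(x).
\end{equation}
Since $G$ is positive and symmetric, and
$2|q\overline q_j|(x)\,|q\overline q_j|(y)\leq
|q(x)|^2|q_j(y)|^2+|q_j(x)|^2|q(y)|^2$, we have Wolpert's inequality
\begin{equation}\label{III}
{\rm I}(q)\geq{\rm II}(q).
\end{equation}

\section{Uniform negativity of the Ricci curvature}\label{sRic}

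\subsection{A test kernel}
For $s>1$ set
$$
p_s:=\frac{s-1}{4\pi}\,u^{-s},\qquad
H_s(x,y):=\sum_{\gamma\in\Gamma}p_s(x,\gamma y).
$$
By (\ref{radial}) the function $p_s(x,\cdot)$ has integral $1$. Each covariant
derivative of $p_s$ is bounded by a constant times $p_s$. So $H_s$ is a smooth
symmetric kernel on $X\times X$, and its series can be differentiated termwise.
It defines a contraction of $L^2(X)$, also denoted by $H_s$.

\begin{lemma}\label{lemOp}
If $1<s\leq2$, then $0\leq H_s\leq D$ as operators on $L^2(X)$.
\end{lemma}

{\bf Proof}. Differentiating $\cosh^{-2s}(d/2)$ we find
$\Delta u^{-s}=s(s-1)u^{-s}-s^2u^{-s-1}$. Equivalently,
$$
\Bigl(1-\frac{\Delta}{s(s-1)}\Bigr)p_s=p_{s+1}.
$$
The kernels $p_{s+m}$ form an approximate identity as $m\to\infty$. So
$H_{s+m}\to1$ strongly, and
$$
H_s=\prod_{m\geq0}\Bigl(1-\frac{\Delta}{(s+m)(s+m-1)}\Bigr)^{-1}.
$$
The factors are functions of $\Delta$ with values in $[0,1]$ on its spectrum. The
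first factor is at most $D$, since $s(s-1)\leq2$. The lemma is proved.

\vskip 2mm
So $H_s$ is a smooth real positive definite kernel. Choose an orthonormal basis
$\{\varphi_k\}$ of the real Hilbert space of functions with this reproducing
kernel. The functions $\varphi_k$ are smooth, and
\begin{equation}\label{mercer}
H_s(x,y)=\sum_k\varphi_k(x)\varphi_k(y),\qquad
\sum_k|\nabla\varphi_k|^2(z)=\frac4{\rho(z)}\,
\partial_z\partial_{\overline w}H_s(z,w)\Big|_{w=z}.
\end{equation}

\begin{lemma}\label{lemPt}
Let $1<s\leq\sqrt2$. Then at every point of $X$
$$
\sum_k\Bigl(\varphi_k^2-\frac12|\nabla\varphi_k|^2\Bigr)\geq
\frac{s-1}{4\pi}\Bigl(1-\frac s2\Bigr).
$$
\end{lemma}

{\bf Proof}. We may assume that the point is $z=0$. Set $h:=u^{-s}$. One has
$$
\log h=s\Bigl(\log(1-|z|^2)+\log(1-|w|^2)-\log(1-z\overline w)
-\log(1-\overline zw)\Bigr).
$$
At $z=0$, with $t=|w|^2$, this gives
$$
\partial_z\log h=s\overline w,\qquad
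\partial_{\overline w}\log h=-\frac{sw}{1-t},\qquad
\partial_z\partial_{\overline w}\log h=s.
$$
Hence
\begin{equation}\label{mixed}
(1-t)\,\partial_z\partial_{\overline w}h(0,w)=\bigl(s(1-t)-s^2t\bigr)\,h(0,w).
\end{equation}
Recall that $\rho(0)=4$. By (\ref{mercer}) the sum in the lemma equals
$(s-1)/4\pi$ times
$$
\sum_{\gamma\in\Gamma}\Bigl(h(0,\gamma0)-\frac12\,{\rm Re}\,
\bigl(\overline{\gamma'(0)}\,(\partial_z\partial_{\overline w}h)(0,\gamma0)\bigr)\Bigr).
$$
The identity contributes $1-s/2$. For any other $\gamma$ set $t=|\gamma0|^2$.
Then $|\gamma'(0)|=1-t$, and $|s(1-t)-s^2t|\leq s^2\leq2$. So by (\ref{mixed})
its contribution is non-negative. The lemma is proved.

\subsection{Localization}
Denote by $P$ the orthogonal projection from all square integrable quadratic
differentials onto $Q(X)$.

\begin{lemma}\label{lemH}
Let $q\in Q(X)$. Let $\varphi$ be a smooth real function such that $\varphi|q|$
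and $|\nabla\varphi||q|$ are square integrable. Then
$$
\|P(\varphi q)\|^2\geq
\int_X\Bigl(\varphi^2-\frac12|\nabla\varphi|^2\Bigr)|q|^2\,dA.
$$
\end{lemma}

{\bf Proof}. We use H\"ormander's estimate on a complete K\"ahler manifold
\cite{De}. For a curve it reads as follows. Let $L$ be a line bundle with a
metric $e^{-\psi}$ such that $\psi_{z\overline z}>0$. Then the $L$-valued form
$v\,dz$ of the least norm which solves $v_{\overline z}=F$ satisfies
$$
\int|v|^2e^{-\psi}\,dx\,dy\leq
\int\frac{|F|^2}{\psi_{z\overline z}}\,e^{-\psi}\,dx\,dy.
$$
Take for $L$ the canonical bundle, with $\psi=\log\rho$. Then
$\psi_{z\overline z}=\rho/2$, and the norm on the left is the one of Section
\ref{s22}. Let $q=f\,dz^2$ and $F=\varphi_{\overline z}f$. The solution of the
least norm is $\varphi q-P(\varphi q)$. Since
$|\nabla\varphi|^2=4|\varphi_{\overline z}|^2/\rho$, we get
$$
\|\varphi q\|^2-\|P(\varphi q)\|^2=\|\varphi q-P(\varphi q)\|^2
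\leq\frac12\int_X|\nabla\varphi|^2|q|^2\,dA.
$$
The lemma is proved.

\subsection{Proof of Theorem \ref{thRic}}
Let $\|q\|=1$ and $s=\sqrt2$. The function $H_s(x,x)=\sum_k\varphi_k^2$ grows at
most polynomially in the height in each cusp. By Lemma \ref{lemPt} the same holds
for $\sum_k|\nabla\varphi_k|^2$. So both functions are integrable against $|q|^2$
and $|q||q_j|$. This allows us to apply Lemma \ref{lemH} to each $\varphi_k$, and
to interchange the sums and integrals below.

Lemma \ref{lemOp} and (\ref{mercer}) give
$$
{\rm II}(q)\geq\sum_j\langle H_s(q\overline q_j),q\overline q_j\rangle
=\sum_{j,k}\Bigl|\int_X\varphi_k\,q\overline q_j\,dA\Bigr|^2
=\sum_k\|P(\varphi_kq)\|^2 .
$$
By Lemmas \ref{lemH} and \ref{lemPt} the last sum is at least
$$
\int_X\sum_k\Bigl(\varphi_k^2-\frac12|\nabla\varphi_k|^2\Bigr)|q|^2\,dA
\geq\frac{(s-1)(2-s)}{8\pi}=\frac{3\sqrt2-4}{8\pi}.
$$
Finally, $-\Ric(\mu)\geq2\,{\rm II}(q)$ by (\ref{ric}) and (\ref{III}). Theorem
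\ref{thRic} is proved.

\section{A formula for the scalar curvature}\label{sSca}

\subsection{The mean value formula}

\begin{lemma}\label{lemMV}
Let $q=f\,dz^2$ be a holomorphic quadratic differential on $\D$ with $|q|$
bounded. Then
$$
\int_\D G_0(0,y)|q|^2\,dA=\frac49\,|q(0)|^2
+\int_\D G_0(0,y)\,|q-f(0)dz^2|^2\,dA .
$$
\end{lemma}

{\bf Proof}. The weight is radial, so $f(0)dz^2$ is orthogonal to
$q-f(0)dz^2$. Further, $|f(0)dz^2|=|q(0)|(1-t)^2$. By (\ref{radial}) and
(\ref{G0}),
$$
\int_\D G_0\cdot(1-t)^4\,dA
=4\int_0^1\Bigl(\frac{1-t^2}2\log\frac1t-(1-t)^2\Bigr)dt
=4\Bigl(\frac49-\frac13\Bigr)=\frac49 .
$$
The lemma is proved.

\subsection{Proof of Theorem \ref{thSca}}
Let $\beta:=N/\Area(X)$ be the mean value of $B$. In the coordinate centered at
$x$ set
$$
k_x:=4\beta\,dz^2,\qquad
E(x):=\int_\D G_0(x,y)\,|K_x-k_x|^2(y)\,dA(y).
$$
Here $K_x$ is lifted to the disc. One has $|k_x(y)|=\beta\,u(x,y)^{-2}$. This
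function has a unique maximum, so it is not $\Gamma$-invariant. Therefore
$K_x\not=k_x$, and $E(x)>0$. So Theorem \ref{thSca} follows from the next
identity.

\begin{proposition}\label{propId}
One has
\begin{equation}\label{identity}
-\Sca(X)=\frac{13}9\cdot\frac{N^2}{\Area(X)}
+\langle D(B-\beta),B-\beta\rangle+\int_XE\,dA .
\end{equation}
Moreover, $E\geq\frac49(B-\beta)^2$.
\end{proposition}

{\bf Proof}. Since $D1=1$, the first term in (\ref{sca}) is
$$
\langle DB,B\rangle=\beta^2\Area(X)+\langle D(B-\beta),B-\beta\rangle .
$$
Unfold the inner integral of the second term to the disc. Apply Lemma
\ref{lemMV} to $K_x$ and to $K_x-k_x$. The remainder term is the same in both
cases. Denoting it by $T(x)\geq0$, we get
$$
\int_XG(x,y)|K_x(y)|^2dA(y)=\frac49B(x)^2+T(x),\qquad
E(x)=\frac49(B(x)-\beta)^2+T(x).
$$
The second equality gives the last claim. Subtract it from the first, and
integrate over $x$. We find that the second term in (\ref{sca}) equals
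$\frac49\beta^2\Area(X)+\int_XE\,dA$. The proposition is proved.

\vskip 2mm
If $X$ is closed, then $\beta=3/4\pi$, and the first term on the right of
(\ref{identity}) is $13(g-1)/4\pi$. Since $0\leq D\leq1$, it follows that
\begin{equation}\label{dE}
\int_XE\,dA\;\leq\;\df(X)\;\leq\;\frac{13}4\int_XE\,dA .
\end{equation}

\section{The size of the defect}\label{sDef}

In this Section $X$ is closed. The letters $c$ and $C$ denote positive absolute
constants, which may change from line to line.

\subsection{Preliminary results}
Since $\beta=3/4\pi$, the differential $k_x$ is the reproducing kernel for square
integrable holomorphic quadratic differentials on $\D$. So $K_x$ is its
Poincar\'e series \cite{K}:
\begin{equation}\label{poinc}
K_x=\sum_{\gamma\in\Gamma}\gamma^*k_x,\qquad
|\gamma^*k_x(y)|=\beta\,u(\gamma^{-1}x,y)^{-2}.
\end{equation}

We use the collar theorem \cite[Chapter 4]{B}. The primitive closed geodesics of
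length $\ell\leq2\,{\rm arcsinh}\,1$ are simple, and have disjoint collars of
half-width $w$, where $\sinh w\,\sinh(\ell/2)=1$. A point with
$r(x)\leq{\rm arcsinh}\,1$ lies in one of these collars. If its distance to the
core geodesic is $a$, then
\begin{equation}\label{collar}
\sinh r(x)=\sinh(\ell/2)\cosh a .
\end{equation}

Set $M(x):=\max(1,1/r(x))$.

\begin{lemma}\label{lemCount}
For all $x,y\in\D$ and $R\geq0$,
$$
\sum_{x'\in\Gamma x,\ d(x',y)\geq R}u(x',y)^{-2}\leq C\,M(x)\,e^{-R}.
$$
\end{lemma}

{\bf Proof}. A disc of diameter $1$ contains at most $CM(x)$ points of
$\Gamma x$. If $r(x)\geq1/2$, this follows by comparing areas. Otherwise any two
such points differ by a power $\gamma^m$ of the translation $\gamma$ along the
core of the collar containing them. For such a point $x'$ one has
$\sinh(d(x',\gamma^mx')/2)\geq|m|\sinh r(x)$, so $|m|\leq C/r(x)$.

The annulus $m\leq d(\cdot,y)\leq m+1$ is covered by $Ce^m$ discs of diameter
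$1$, and $u^{-2}\leq16e^{-2m}$ on it. Summing over $m$ we get the lemma.

\begin{proposition}\label{propSize}
(i) One has $\df(X)\leq C\bigl(\Lambda(X)+\int_Xe^{-2r(x)}dA\bigr)$.

(ii) For every $R$ there is $c_R>0$, depending only on $R$, such that
$\df(X)\geq c_R\,\Area\{r\leq R\}$.

(iii) One has $\df(X)\geq c\,\Lambda(X)$.
\end{proposition}

{\bf Proof}. By (\ref{dE}) it suffices to estimate the integral of $E$.

\vskip 2mm
{\it Proof of (i)}. Write $r=r(x)$ and $d=d(x,y)$. The points $\gamma^{-1}x$ with
$\gamma\not=1$ lie at distance at least $2r-d$ from $y$. By (\ref{poinc}) and
Lemma \ref{lemCount},
$$
|K_x-k_x|(y)\leq CM(x)\min(1,e^{d-2r}).
$$
The measure $G_0\,dA$ gives the annulus $m\leq d\leq m+1$ a mass at most
$Ce^{-m}$. Hence
$$
E(x)\leq CM(x)^2\sum_{m\geq0}e^{-m}\min(1,e^{2m-4r})\leq CM(x)^2e^{-2r}.
$$
The set $\{r\leq1/2\}$ is contained in the collars of the geodesics of length
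$\ell\leq1$. The area element of a collar is $\ell\cosh a\,da$. So by
(\ref{collar}) the integral of $r^{-2}$ over the part of this set in one collar
is at most $C/\ell$. This gives (i).

\vskip 2mm
{\it Proof of (ii)}. Let $r(x)\leq R$. Some $\gamma\not=1$ moves $x$ by at most
$2R$. Replacing it by a power if necessary, we may assume that
$1\leq d(x,\gamma x)\leq2R+2$. The kernel $G_0$ is bounded below on compact sets,
and $K_x-k_x$ is holomorphic. So the mean value inequality gives
$$
|K_x-k_x|(y)\leq C_R\,E(x)^{1/2}\qquad\mbox{for }d(x,y)\leq2R+2 .
$$
Apply this at $y=x$ and $y=\gamma x$. The function $|K_x|$ has the same value at
these two points, while the values of $|k_x|$ differ by at least
$\beta(1-\cosh^{-4}(1/2))$. Therefore $E(x)\geq c_R$.

\vskip 2mm
{\it Proof of (iii)}. Let $\alpha$ be a primitive geodesic of length
$\ell\leq1$. Take $x_0\in\alpha$, and evaluate (\ref{poinc}) at $x_0$. The
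translations along the lift of $\alpha$ through $z=0$ have $\gamma'(0)>0$. So
their contribution to $B(x_0)$ is
$$
\beta\sum_{m\in{\mathbb Z}}\cosh^{-4}(m\ell/2)\geq c/\ell .
$$
All other points of the orbit are at distance at least $2w$. By Lemma
\ref{lemCount} they contribute at most $C\ell^{-1}e^{-2w}\leq C\ell$ in absolute
value. So $B(x_0)\geq c/\ell$, provided that $\ell$ is less than an absolute
constant $\ell_0$.

By the same lemma, $|K_{x_0}|\leq C/\ell$ everywhere. So by Cauchy's estimate
there is an absolute constant $0<\delta\leq1$ such that
$|K_{x_0}(x)|\geq B(x_0)/2$ for $d(x,x_0)\leq\delta$. For these $x$,
$$
B(x)\geq\frac{|K_{x_0}(x)|^2}{B(x_0)}\geq\frac c\ell .
$$
Decreasing $\ell_0$, we get $E\geq\frac49(B-\beta)^2\geq c/\ell^2$ on the
$\delta$-neighborhood of $\alpha$. This neighborhood has area at least
$2\delta\ell$. So the integral of $E$ over it is at least $c/\ell$.

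If $\ell_0\leq\ell\leq1$, then $r\leq2$ on the same neighborhood, and the same
bound follows from the proof of (ii). The neighborhoods lie in disjoint collars.
The proposition is proved.

\vskip 2mm
{\bf Proof of Theorem \ref{thExt}}. The condition on the scalar curvature means
that $\df(X_j)=o(\Area(X_j))$. Benjamini--Schramm convergence is equivalent to
$\int e^{-2r}dA=o(\Area(X_j))$. It remains to apply Proposition \ref{propSize}.

\subsection{Optimality: proof of Theorem \ref{thOpt}}
{\it Proof of (i)}. Buser and Sarnak \cite{BS} constructed closed surfaces of
arbitrarily large genus with systole at least $\frac43\log g-C$. For these
surfaces $e^{-2r}\leq Cg^{-4/3}$, and $\Lambda=0$ once $g$ is large. So
$\df\leq Cg^{-1/3}$ by Proposition \ref{propSize}(i).

\vskip 2mm
{\it Proof of (ii)}. We estimate the mean value of $\df$. Bridgeman and Wu
\cite{BW} showed that the mean value of $-\Sca$ is comparable to $g$. To get the
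precise bound we use intersection numbers on the stack $\overline\M_g$.

Let $g_{i\overline j}$ and $\Ric_{i\overline j}$ be the metric and Ricci tensors
in holomorphic coordinates $t_i$. Set
$$
\omega:=\frac{i}{2\pi^2}\sum g_{i\overline j}\,dt_i\wedge d\overline t_j,\qquad
\theta:=-\frac i{2\pi}\sum\Ric_{i\overline j}\,dt_i\wedge d\overline t_j .
$$
Then
\begin{equation}\label{trace}
N\,\theta\wedge\omega^{N-1}=-\pi\,\Sca\cdot\omega^N .
\end{equation}
By Wolpert \cite{W2}, \cite{W3}, the form $\omega$ extends to a closed positive
current on $\overline\M_g$ with continuous local potentials. Its class is
$\kappa=12\lambda-\delta$, where $\lambda$ is the Hodge class and $\delta$ is the
boundary class. One has $\int_{\M_g}\omega^N=\kappa^N$.

The positive form $\theta$ is the Chern form of the line bundle $\det Q(X)$ with
its $L^2$-metric. This bundle extends to $\overline\M_g$ as the determinant of
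the direct image of the square of the relative dualizing sheaf. By Mumford
\cite{Mu} its class is $13\lambda-\delta=(13\kappa+\delta)/12$.

Let $\sigma$ be a local generator of this bundle near a nodal curve. Then
$\|\sigma\|$ is bounded below. Indeed, the Gram determinant only decreases if we
restrict the integrals to the complement of small fixed neighborhoods of the
nodes, and there the hyperbolic metrics converge. So the plurisubharmonic
function $-\log\|\sigma\|^2$ is locally bounded above, and extends across the
boundary. Thus $\theta$ extends to a closed positive current in the class
$(13\kappa+\delta)/12$. Its Bedford--Taylor product with $\omega^{N-1}$ is a
positive measure on $\overline\M_g$, whose total mass is the intersection number.
Therefore
$$
\int_{\M_g}\theta\wedge\omega^{N-1}\leq
\frac{13\,\kappa^N+\delta\cdot\kappa^{N-1}}{12}.
$$
Since $13N/12\pi=13(g-1)/4\pi$, formula (\ref{trace}) shows that the mean value
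of $\df$ is at most
$$
\frac{N}{12\pi}\cdot\frac{\delta\cdot\kappa^{N-1}}{\kappa^N}.
$$

Let $V_{g,n}=(2\pi^2)^m\kappa^m/m!$, where $m=3g-3+n$, be the Weil--Petersson
volumes. The class $\delta$ is one half of the sum of the images of
$\overline\M_{g-1,2}$ and of $\overline\M_{i,1}\times\overline\M_{g-i,1}$,
$1\leq i\leq g-1$, under the gluing maps. The class $\kappa$ pulls back to the
sum of the classes $\kappa$ of the factors. So the last expression equals
$$
\frac\pi{12}\cdot
\frac{V_{g-1,2}+\sum_{i=1}^{g-1}V_{i,1}V_{g-i,1}}{V_{g,0}}.
$$
Mirzakhani \cite{Mi} proved that $V_{g-1,2}/V_{g,0}=1+O(1/g)$, and that
$\sum_iV_{i,1}V_{g-i,1}=O(V_{g,0}/g)$. Theorem \ref{thOpt} is proved.

\section{Superharmonicity of determinants: proof of Corollary \ref{corZ}}
\label{sDet}

Let $\Theta_m$ be the curvature of the line bundle $\det H^0(X,K_X^m)$ with its
$L^2$-metric. Set $Z_1:=\det'\Delta$, and $Z_m:=Z(m)$ for $m\geq2$. The local
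index theorem \cite{ZT}, see also \cite{FRZ}, says that
\begin{equation}\label{index}
\partial_\mu\overline\partial_\mu\log Z_m
=\frac{6m^2-6m+1}{12\pi}\,\|\mu\|^2-\Theta_m(\mu,\mu).
\end{equation}

For $m=2$ one has $\Theta_2=-\Ric$. Taking the trace of (\ref{index}) we get
$$
\Box\log Z(2)=\frac{13N}{12\pi}+\Sca=-\df .
$$
This is negative by Theorem \ref{thSca}.

Now let $m=1$. Choose a basis $\omega_a=f_a\,dz$ of holomorphic $1$-forms with
$\int f_a\overline f_b\,dx\,dy=\delta_{ab}$. The classical formula for the
curvature of the Hodge bundle is
$$
\Theta_1(\mu,\mu)=\sum_{a,b}\Bigl|\int_X\mu f_af_b\,dx\,dy\Bigr|^2 .
$$
If $\mu$ corresponds to $q$, the integral is the scalar product of
$\omega_a\omega_b$ and $q$ in $Q(X)$. Set $B_1:=\sum_a|f_a|^2/\rho$, so that
$\int_XB_1\,dA=g$. The trace of $\Theta_1$ is
$$
\sum_{a,b}\|\omega_a\omega_b\|^2=\int_XB_1^2\,dA\geq\frac{g^2}{4\pi(g-1)} .
$$
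Therefore
$$
\Box\log{\det}'\Delta\leq\frac{g-1}{4\pi}-\frac{g^2}{4\pi(g-1)}
=-\frac{2g-1}{4\pi(g-1)}<-\frac1{2\pi}.
$$
At a local minimum the Laplacian of a function is non-negative. Corollary
\ref{corZ} is proved.

\end{document}
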